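\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\DeclareMathOperator{\rt}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The closure of the set of 3D dielectric metamaterials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
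High-contrast dielectric composites can display effective behaviors, such as artificial magnetism, that none of their constituents has. We determine all the behaviors that can be obtained in this way. We consider the Maxwell system in $\R^3$ with permeability $1$ and an arbitrary sequence of scalar permittivities $\eps_n\ge1$, equal to $1$ outside a bounded Lipschitz domain. No periodicity or uniform upper bound is assumed, and the limit may be nonlocal in space and time. We prove that a response is the limit of such a sequence, at all frequencies of the upper half-plane or equivalently in the time domain, if and only if it satisfies an explicit family of power inequalities with matrix-valued weights. Two phases are enough. It follows that the attainable laws form a convex cone, and that lossless dielectrics can imitate every structure made of passive, reciprocal, non-magnetic materials, metals included. The criterion is strictly stronger than passivity, reciprocity and relativistic causality: the hydrodynamic plasma law is attainable exactly when its sound speed is at most $\sqrt{2/3}$ times the speed of light.
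\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and description of the model}

\para{Physical background and earlier mathematical work.}
An ordinary transparent dielectric is non-magnetic, and its permittivity is at least that of vacuum. A fine mixture of such materials can behave very differently. Bouchitt\'e, Bourel and Felbacq \cite{BBF} proved that a bounded array of inclusions with period $\eta$ and permittivity of order $\eta^{-2}$ acts, as $\eta\to0$, like a medium with a resonant, sign-changing permeability. They proposed these arrays as a substitute for the metallic split rings of \cite{Pendry}, which were homogenized in \cite{BS}. Other geometries and constituents give a negative permittivity \cite{BB} or a negative index \cite{LS}. Milton \cite{Milton} showed that hierarchical laminates of metamaterials approach any pair of real symmetric permittivity and permeability tensors at one given frequency. Further families are treated in \cite{SU,CGS}. The limit need not be described by such a pair at all: wire media are spatially dispersive \cite{Belov} and lead to nonlocal equations \cite{BF}.

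One would like to know the set of \emph{all} limits. For scalar Dirichlet obstacles this question was answered by Dal Maso and Mosco \cite{DM}, and for static diffusion and elasticity by Camar-Eddine and Seppecher \cite{CS1,CS2}. Milton and Seppecher \cite{MS} proposed the same program for the Maxwell system. They took its first steps, formally and at a fixed frequency, using materials in which both permittivity and permeability may be zero or infinite. There is a compactness theory for uniformly bounded nonlocal coefficients \cite{Waurick}, and a stability theory for uniformly regular conductors \cite{LRX}, but we know of no description of the closure. One obstacle has no static counterpart. No part of the microstructure can carry a signal faster than light, and a characterization has to say exactly what is left of this restriction in the limit.

\para{Our contribution.}
We determine the closure of the set of dielectric media contained in a bounded domain (Theorem \ref{t.main}). Three features of the result and of its proof deserve mention.

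\smallskip
-- The criterion is one family of inequalities, linear in the effective law. It compares the current induced in one experiment with the field observed in another. Identities for such cross powers are used to bound the performance of photonic devices \cite{KM,SKLM}, and our weights are matrix versions of those of Agmon \cite{Agmon}. What is new is a list of inequalities which survives homogenization and is complete.

\smallskip
-- The criterion contains a geometric restriction which does not follow from causality. A fast oscillation of the field in a direction $n$ transports energy only in the plane $n^\perp$. This is the origin of the factor $2/3$ in Theorem \ref{t.plasma}.

\smallskip
-- The construction never computes a homogenized limit. Given finitely many fields and currents, we first cancel their cross powers, in a weak norm, by adding concentrated oscillations. This step is borrowed from convex integration \cite{Nash,MoS}. We then prove that fields and currents with small cross powers are close to fields and currents with disjoint supports (Proposition \ref{p.sep}), and we put the dielectric where the currents are. As in \cite{CS1,MS}, a network serves as an intermediate object. Its key component is an ideal transformer, inspired by the transmission-line transformers of Guanella \cite{Guanella}.

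\para{Notations.}
\begin{itemize}
\item $B_r$ is the open ball of $\R^3$ with center $0$ and radius $r$, and $D$ is the open unit disc of $\R^2$.
\item $(e_k)$ and $(\iota_a)$ are the canonical bases of $\R^3$ and $\R^N$. The indices $a,b$ run from $1$ to $N$.
\item $V$ is the real space $H(\rt;\R^3)$, with $\|u\|_V^2=\int|u|^2+|\rt u|^2$. Its dual $V'$ is a space of distributions, and $\langle\cdot,\cdot\rangle$ is the duality bracket.
\item For $j\in V'$ and $u\in V$, $j\cdot u$ is the distribution $\xi\mapsto\langle j,\xi u\rangle$.
\item For a family $(u,j)=(u_a,j_a)_{a\le N}$ we put $\|(u,j)\|^2=\sum_a\|u_a\|_V^2+\|j_a\|_{V'}^2$.
\end{itemize}

\para{Geometry and constitutive parameters.}
We fix a bounded open set $\Omega\subset\R^3$ with Lipschitz boundary. Units are such that the permittivity and permeability of vacuum, and hence the speed of light, equal $1$. The permeability is $1$ everywhere. A \emph{dielectric} is a real function
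\[
\eps\in L^\infty(\R^3),\qquad \eps\ge1,\qquad \eps=1\ \text{ outside }\Omega .
\]
It is \emph{two-phase} if $\eps=1+m\,1_\Sigma$, where $m>0$ and $\Sigma\Subset\Omega$ is open. The composites of \cite{BBF} are dielectrics in this sense when their permittivities are real and at least $1$.

\para{Radiation problem.}
A source current $J$ of frequency $\omega$ creates a field satisfying $\rt E=i\omega H$ and $\rt H=-i\omega\eps E+J$. We take $\omega=is$ with $s>0$, and write $u=E$, $f=-sJ$. The system becomes
\begin{equation}\label{maxwell}
L_su+s^2(\eps-1)u=f\quad\text{in }\R^3,\qquad L_s:=\rt\rt+s^2 .
\end{equation}
For $f\in V'$ it has a unique solution $u=R_\eps(s)f$ in $V$.

\begin{definition}\label{d.att}
A \emph{response} is any map $(s,f)\mapsto R(s)f$ from $(0,\infty)\times V'$ to $V$. We write $R_n\to R$ if $R_n(s)f\rightharpoonup R(s)f$ weakly in $V$ for all $s$ and $f$. A response $R$ is \emph{attainable} if $R_{\eps_n}\to R$ for some sequence of dielectrics $\eps_n$.
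\end{definition}

\begin{remark}
The same sequence must serve for all sources and all frequencies. The operators $R_\eps(s)$ are holomorphic in $\{\Re s>0\}$ and locally bounded there, uniformly in $\eps$. By Vitali's theorem, convergence extends to every frequency with $\Im\omega>0$.

For $f\in L^2$, $R_\eps(s)f$ is also the Laplace transform of the solution of
\[
\eps\,\partial_t^2A+\rt\rt A=0,\qquad A(0)=0,\qquad \eps\,\partial_tA(0)=f,
\]
and conservation of energy gives $\|\partial_tA\|_{L^2}\le\|f\|_{L^2}$. By Ascoli's theorem and the injectivity of the Laplace transform, convergence of the responses is equivalent to weak $L^2$ convergence of these solutions at each time.
\end{remark}

\section{Presentation of the results}

We first record that every sequence of dielectrics has an effective behavior, up to a subsequence.

\begin{lemma}\label{l.compact}
One has $\|R_\eps(s)\|_{V'\to V}\le\max(1,s^{-2})$. The closure of the set of all $R_\eps$ for the topology of pointwise weak convergence is compact and metrizable. In particular it coincides with the set of attainable responses.
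\end{lemma}

\begin{proof}
Put $|u|_s^2=\int|\rt u|^2+s^2\eps|u|^2$. The bound follows from $|u|_s^2\ge\min(1,s^2)\|u\|_V^2$. Let $u=R_\eps(s)f$ and $u'=R_\eps(s')f$. Testing the difference of the two equations with $u-u'$ gives
\[
|u-u'|_s\le\frac{|s^2-s'^2|}{ss'}\,|u'|_{s'} .
\]
Thus $R_\eps(s)$ is locally Lipschitz in $s$, uniformly in $\eps$. Linearity and these bounds pass to the closure. On the closure, the topology is therefore determined by countably many of the numbers $\langle g,R(s)f\rangle$. Compactness follows from Tychonoff's theorem.
\end{proof}

\subsection{Effective laws and admissible weights}

An \emph{experiment} on a response $R$ is a finite list of parameters $s_a>0$, not necessarily distinct, and of sources $f_a\in V'$. Its \emph{fields} and \emph{currents} are
\begin{equation}\label{experiment}
u_a=R(s_a)f_a,\qquad j_a=f_a-L_{s_a}u_a\qquad(a=1,\dots,N).
\end{equation}
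For a dielectric, $j_a=s_a^2(\eps-1)u_a$ is $s_a$ times the polarization current.

Let $Z$ be the compact set of all $z=(\phi,\psi)\in\R^N\times(\R^3)^N$ such that $|z|=1$ and
\begin{equation}\label{coplanar}
\psi_1,\dots,\psi_N\ \text{ are orthogonal to a common unit vector.}
\end{equation}
For $M\in C_c^\infty(\R^3;\R^{N\times N})$, not necessarily symmetric, we set
\begin{equation}\label{qM}
q_M(x,z)=\sum_{a,b}\Big[M_{ab}(x)\big(\psi_a\cdot\psi_b+s_a^2\phi_a\phi_b\big)+\phi_b\,\psi_a\cdot\nabla M_{ab}(x)\Big].
\end{equation}
The weight $M$ is \emph{admissible} for $s_1,\dots,s_N$ if $q_M\ge0$ on $\ov\Omega\times Z$. This is a pointwise condition on $M$ and $\nabla M$, and it does not involve $R$.

\subsection{Main result}

\begin{theorem}\label{t.main}
For a response $R$ the following assertions are equivalent.
\begin{itemize}
\item[(a)] $R$ is attainable.
\item[(b)] $R_{\eps_n}\to R$ for a sequence of two-phase dielectrics $\eps_n$.
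\item[(c)] In every experiment the currents are supported in $\ov\Omega$, and
\begin{equation}\label{ineq}
\sum_{a,b}\langle j_a,M_{ab}\,u_b\rangle\ \ge\ 0\qquad\text{for every admissible weight }M .
\end{equation}
\item[(d)] In every experiment the currents are supported in $\ov\Omega$, and there is a finite positive measure $\pi$ on $\ov\Omega\times Z$ such that, for all $a,b$ and all $\xi\in C_c^\infty(\R^3)$,
\begin{equation}\label{balance}
\langle j_a,\xi u_b\rangle=\int\Big[\xi(x)\big(\psi_a\cdot\psi_b+s_a^2\phi_a\phi_b\big)+\phi_b\,\psi_a\cdot\nabla\xi(x)\Big]\,d\pi(x,z).
\end{equation}
\end{itemize}
\end{theorem}

The proof is prepared in Sections \ref{s.prelim}--\ref{s.circuit} and completed in Section \ref{s.proof}. It also shows that the attainable responses are exactly the limits of perfectly conducting obstacles $\Sigma_n\Subset\Omega$ (Remark \ref{r.pec}).

\begin{remark}
The familiar physical principles are special cases of \eqref{ineq}. Take $N=2$, $s_1=s_2$, and $M$ antisymmetric and constant near $\ov\Omega$. Then $\pm M$ are both admissible, which gives reciprocity. General constant weights give the Pick-type conditions that express passivity. For $N=1$, admissibility means $|\nabla M|\le2sM$, the Agmon condition associated with propagation at speed at most $1$. Identity \eqref{balance} is a Poynting theorem for the microstructure: the power it receives is stored, or is carried away by hidden waves, each of which moves in a plane.
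\end{remark}

\begin{remark}
The theorem has two limitations. The approximating structures have several length scales, and we give no bound on their contrast. Moreover we do not claim convergence at an individual real frequency, where lossless approximating structures may resonate.
\end{remark}

\subsection{Metals, spatial dispersion and a speed limit}

By a \emph{law} we mean a family of bounded, symmetric, non-negative operators $Y(s):V\to V'$, $s>0$, whose values are supported in $\ov\Omega$. It describes the constitutive relation $j=Y(s)u$, and we call it attainable if the response $(L_s+Y(s))^{-1}$ is. For instance, effective tensors as in \cite{BBF} correspond to
\[
Y(s)u=s^2\,1_\Omega\,(\eps^{\rm eff}-\Id)u+\rt\Big(1_\Omega\big(\mu^{\rm eff}(is)^{-1}-\Id\big)\rt u\Big).
\]
By Theorem \ref{t.main}, a law is attainable if and only if
\begin{equation}\label{ineqY}
\sum_{a,b}\langle Y(s_a)u_a,M_{ab}u_b\rangle\ge0
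\end{equation}
for all $N$, all $s_a>0$, all $u_a\in V$ and all admissible $M$. This condition is linear in $Y$.

\begin{corollary}\label{c.cone}
The attainable laws form a convex cone.
\end{corollary}

A passive, reciprocal, non-magnetic material, with instantaneous permittivity at least $1$, has a law which is multiplication by a matrix of the form
\begin{equation}\label{local}
s^2\big(\eps(x,is)-\Id\big)=s^2X(x)+\int_{[0,\infty)}\frac{s^2}{s^2+\lambda}\,dm_x(\lambda).
\end{equation}
Here the matrix $X(x)$ and the matrix-valued measure $m_x$ are symmetric and non-negative. We assume that \eqref{local} is bounded and measurable in $x$ for each $s$, and vanishes outside $\Omega$. Ohmic conductors and the Drude and Lorentz models, with or without damping, are of this form. The next statement confirms, in the topology of Definition \ref{d.att}, the expectation in \cite{BBF} that dielectrics can replace metallic resonators.

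\begin{corollary}\label{c.metal}
Every limit of responses of media of the form \eqref{local} is a limit of responses of lossless, non-dispersive, two-phase dielectrics.
\end{corollary}

Spatial dispersion is usually modeled by internal variables which propagate. Given bounded measurable matrix fields $A_1,A_2,A_3,B$ of size $n\times m$ and $K$ of size $n\times3$, define a law by
\begin{equation}\label{internal}
\langle Y(s)u,u\rangle=\inf_{p\in C^\infty(\ov\Omega;\R^m)}\int_\Omega\Big|\sum_{k=1}^3A_k\partial_kp+Bp+Ku\Big|^2+s^2|p|^2 .
\end{equation}

\begin{theorem}\label{t.internal}
If $\sum_kA_kA_k^T\le\frac23\Id$ almost everywhere, then the law \eqref{internal} is attainable, whatever $m$, $n$, $B$ and $K$.
\end{theorem}

The hypothesis holds as soon as the operator norms of the $A_k$ are at most $\frac{\sqrt2}{3}$. Thus any system \eqref{internal} whose internal waves travel at less than $0.47$ times the speed of light can be imitated by one dielectric material. This includes chiral systems, such as the one with integrand $|\beta\rt p+\omega_0p+\omega_pu|^2+s^2|p|^2$, for which the hypothesis reads $\beta^2\le1/3$.

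The constant $2/3$ is optimal, as the last theorem shows.

\begin{theorem}\label{t.plasma}
Let $\kappa>0$ and let $\Lambda$ be a constant symmetric $3\times3$ matrix with eigenvalues $c_1^2,c_2^2,c_3^2$, where $c_k>0$. The law
\begin{equation}\label{plasma}
\langle Y(s)u,u\rangle=\min_{p\in H^1(\Omega)}\int_\Omega\Lambda(\nabla p+\kappa u)\cdot(\nabla p+\kappa u)+s^2p^2
\end{equation}
is attainable if and only if
\[
\max_kc_k\le1\qquad\text{and}\qquad c_1^2+c_2^2+c_3^2\le2 .
\]
\end{theorem}

For $\Lambda=\beta^2\Id$ and $\omega_p=\kappa\beta$, \eqref{plasma} is the hydrodynamic model of an electron gas. Its transverse and longitudinal permittivities are
\[
\eps_T=1-\frac{\omega_p^2}{\omega^2},\qquad \eps_L=1-\frac{\omega_p^2}{\omega^2-\beta^2|k|^2}.
\]
For every $\beta\le1$ this model is passive and reciprocal, and it transmits no signal faster than light. Yet for $2/3<\beta^2\le1$ it is not the limit of any sequence of non-magnetic composites, whether dielectric or metallic.

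\section{Analysis of the examples}

In this section we take Theorem \ref{t.main} for granted and prove its consequences. Let $M$ be admissible. Taking $\phi=0$ with parallel vectors $\psi_a$, and then $\psi=0$, we see that on $\ov\Omega$
\begin{equation}\label{gram}
\sum_{a,b}M_{ab}G_{ab}\ge0,\qquad\sum_{a,b}M_{ab}s_a^2G_{ab}\ge0\qquad\text{for every symmetric }G\ge0 .
\end{equation}

\subsection{Local materials}

\begin{proof}[Proof of Corollary \ref{c.metal}]
The identity
\[
\frac{s_a^2}{s_a^2+\lambda}=\frac{s_a^2s_b^2}{(s_a^2+\lambda)(s_b^2+\lambda)}+s_a^2\,\frac{\lambda}{(s_a^2+\lambda)(s_b^2+\lambda)}
\]
shows that, for the law \eqref{local}, $Y(s_a)u_a\cdot u_b=G_{ab}+s_a^2G'_{ab}$ almost everywhere, with $G$ and $G'$ symmetric and non-negative. Hence \eqref{ineqY} follows from \eqref{gram}, and the law is attainable. Limits of attainable responses are attainable by Lemma \ref{l.compact}, and they satisfy (b) in Theorem \ref{t.main}.
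\end{proof}

\subsection{Internal variables}

\begin{lemma}\label{l.T}
Let $T$ be a symmetric $3\times3$ matrix with $0<T\le\Id$ and $\tr T=2$. For $\sigma\in\R^n$ and $i\le m$, let $\xi^i(\sigma)\in\R^3$ be the vector with components $(A_k^T\sigma)_i$, $k=1,2,3$. Assume that almost everywhere
\begin{equation}\label{hypT}
\sum_{i=1}^mT^{-1}\xi^i(\sigma)\cdot\xi^i(\sigma)\le|\sigma|^2\qquad\text{for all }\sigma\in\R^n .
\end{equation}
Then the law \eqref{internal} is attainable.
\end{lemma}

\begin{proof}
Let $t_k$ be the eigenvalues of $T$, and let $\Pi_k$ be the projection onto the plane orthogonal to the $k$-th vector of an orthonormal eigenbasis. The numbers $1-t_k$ are non-negative with sum $1$, and $T=\sum_k(1-t_k)\Pi_k$. Given $\phi\in\R^N$ and arbitrary $\xi_a\in\R^3$, we apply $q_M\ge0$ with $\psi_a=\Pi_kT^{-1}\xi_a$ and average over $k$ with weights $1-t_k$. This gives
\begin{equation}\label{averaged}
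\sum_{a,b}\Big[M_{ab}\big(T^{-1}\xi_a\cdot\xi_b+s_a^2\phi_a\phi_b\big)+\phi_b\,\xi_a\cdot\nabla M_{ab}\Big]\ge0\quad\text{on }\ov\Omega .
\end{equation}

Let $\mathcal A$ be the closure in $L^2\times L^2$ of the set of pairs $(p,\sum A_k\partial_kp)$ with $p$ smooth. For $u=u_a$ and $s=s_a$, the infimum in \eqref{internal} is attained at some $(p_a,\alpha_a)\in\mathcal A$. With $\sigma_a=\alpha_a+Bp_a+Ku_a$ we have $Y(s_a)u_a=1_\Omega K^T\sigma_a$ and
\[
\int_\Omega\sigma_a\cdot(\alpha+Bp)+s_a^2\,p_a\cdot p=0\qquad\text{for all }(p,\alpha)\in\mathcal A .
\]
The pair $\big(M_{ab}p_b,\ M_{ab}\alpha_b+\sum_k\partial_kM_{ab}\,A_kp_b\big)$ belongs to $\mathcal A$. Using it as a test pair, we obtain
\[
\langle Y(s_a)u_a,M_{ab}u_b\rangle=\int_\Omega M_{ab}\big(\sigma_a\cdot\sigma_b+s_a^2\,p_a\cdot p_b\big)+\sum_ip_{b,i}\,\xi^i(\sigma_a)\cdot\nabla M_{ab}.
\]
By \eqref{hypT} the matrix $G_{ab}=\sigma_a\cdot\sigma_b-\sum_iT^{-1}\xi^i(\sigma_a)\cdot\xi^i(\sigma_b)$ is non-negative. After summation over $a,b$, the integrand is $\sum M_{ab}G_{ab}$ plus $m$ expressions of the form \eqref{averaged}. This proves \eqref{ineqY}.
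\end{proof}

Theorem \ref{t.internal} is the case $T=\frac23\Id$.

\subsection{The speed limit}

\begin{proof}[Proof of Theorem \ref{t.plasma}]
The two conditions mean $\Lambda\le\Id$ and $\tr\Lambda\le2$. If they hold, put
\[
T=\Lambda+\frac{2-\tr\Lambda}{3-\tr\Lambda}\,(\Id-\Lambda).
\]
Then $\Lambda\le T\le\Id$ and $\tr T=2$. The law \eqref{plasma} is of the form \eqref{internal} with $m=1$ and $\xi^1(\sigma)=\Lambda^{1/2}\sigma$. So \eqref{hypT} holds and the law is attainable.

Conversely, assume that the law is attainable. It is proportional to $\kappa^2$, so by Corollary \ref{c.cone} we may take $\kappa=1$.

\para{Step 1: choice of an experiment.}
Fix a ball $B\Subset\Omega$ and a basis $(u_a)$ of the space of affine fields with $\dv(\Lambda u)=0$, such that $u_k=e_k$ for $k=1,2,3$. By cutting off a vector potential of $\Lambda u_a$, we modify $u_a$ outside $B$ so that $u_a\in C_c^\infty(\Omega)$ and still $\dv(\Lambda u_a)=0$. The minimizer in \eqref{plasma} is then $0$, and the current is $\Lambda u_a$ for every $s$. We include each of these fields twice: with $s=1$ under the label $a$, and with $s=2$ under the label $a'$.

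We add one more field, with label $0$ and $s=1$. Choose $j_0\in C_c^\infty(B;\R^3)$ with $p:=\dv j_0\not\equiv0$, and put $u_0=\Lambda^{-1}j_0-\nabla p$. The minimizer for $u_0$ is $p$, and the current is $j_0$.

Let $\pi$ be the measure given by (d) for this experiment. For a function $\Xi(z)$ we denote by $\ov\Xi$ the projection of the measure $\Xi\pi$ onto $\ov\Omega$.

\para{Step 2: identification of $\pi$.}
Take $\xi=1$ near $\ov\Omega$ in \eqref{balance}. The four pairs of labels $(a,a)$, $(a,a')$, $(a',a)$, $(a',a')$ give the same left-hand side. Comparing the two mixed pairs, we get $\int\phi_a\phi_{a'}\,d\pi=0$. Subtracting the mixed pairs from the other two, we get
\[
\int\big(|\psi_a-\psi_{a'}|^2+\phi_a^2+4\phi_{a'}^2\big)\,d\pi=0 .
\]
Hence $\phi_a=0$ $\pi$-almost everywhere for $a\ge1$. For $a,b\ge1$, identity \eqref{balance} for the pairs $(a,b)$, $(0,a)$ and $(a,0)$ now yields
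\begin{equation}\label{three}
\ov{\psi_a\cdot\psi_b}=\Lambda u_a\cdot u_b,\qquad\ov{\psi_0\cdot\psi_a}=j_0\cdot u_a,\qquad\dv\ov{\phi_0\psi_a}=\dv(p\Lambda u_a).
\end{equation}
Let $\Psi(z)$ be the matrix with columns $\psi_1,\psi_2,\psi_3$. Expanding $|\psi_a-\Psi u_a(x)|^2$ and using the first relation, we find $\psi_a=\Psi u_a(x)$ $\pi$-almost everywhere on $B\times Z$.

By the third relation, the matrix-valued measure $S=\ov{\phi_0\Psi}\,\Lambda^{-1}-p\,\Id$ satisfies $\dv(Sv)=0$ in $B$ for every divergence-free affine field $v$. Constant fields give $\sum_i\partial_iS_{ik}=0$. The other fields then show that $S$ is orthogonal to all traceless matrices. So $S$ is a scalar multiple of $\Id$, and the scalar has zero gradient. Thus, for a constant $c$,
\begin{equation}\label{flux}
\ov{\phi_0\Psi}=(p+c)\Lambda\quad\text{in }B .
\end{equation}

\para{Step 3: conclusion.}
Let $\psi^*=\Psi\Lambda^{-1}j_0(x)$. By \eqref{three}, both $\int\psi_0\cdot\psi^*d\pi$ and $\int|\psi^*|^2d\pi$ equal $\int\Lambda^{-1}j_0\cdot j_0$. Hence $\int|\psi_0|^2d\pi\ge\int\Lambda^{-1}j_0\cdot j_0$. On the other hand, the pair $(0,0)$ gives
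\[
\int\big(|\psi_0|^2+\phi_0^2\big)\,d\pi=\int j_0\cdot u_0=\int\Lambda^{-1}j_0\cdot j_0+\int p^2 .
\]
Therefore $\int\phi_0^2\,d\pi\le\int p^2$.

By \eqref{coplanar} the matrix $\Psi$ has rank at most $2$, so $(\tr\Psi)^2\le2\sum_{k\le3}|\psi_k|^2$. We use \eqref{flux}, the relation $\int p=0$, the Cauchy--Schwarz inequality and \eqref{three}:
\[
\tr\Lambda\int p^2=\int p\,\phi_0\tr\Psi\,d\pi\le\Big(\int p^2\Big)^{1/2}\Big(2\tr\Lambda\int p^2\Big)^{1/2}.
\]
Thus $\tr\Lambda\le2$. For a unit vector $e$, we repeat this computation with $\Psi e\cdot e$ in place of $\tr\Psi$. Since $(\Psi e\cdot e)^2\le|\Psi e|^2$, it gives $\Lambda e\cdot e\le1$.
\end{proof}

\section{Preliminary background}\label{s.prelim}

\subsection{Currents}

Every $j\in V'$ can be written $j=g+\rt H$ with $g,H\in L^2$, and $\|\rt H\|_{V'}\le\|H\|_{L^2}$. If $j$ has compact support in $\Omega$, multiplication by a cut-off function shows that $g$ and $H$ can be chosen with compact support in $\Omega$.

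The Fourier symbol of $L_1^{-1}$ is $(\Id+k\otimes k)/(1+|k|^2)$, so that
\[
\|j\|_{V'}^2=\|j\|_{H^{-1}}^2+\|\dv j\|_{H^{-1}}^2 .
\]
Since $L^{4/3}(\Omega)$ embeds compactly in $H^{-1}(\R^3)$, we obtain the following criterion.

\begin{lemma}\label{l.L43}
Let $j^n$ be supported in $\ov\Omega$. If $j^n\rightharpoonup0$ and $\dv j^n\rightharpoonup0$ weakly in $L^{4/3}(\R^3)$, then $j^n\to0$ strongly in $V'$.
\end{lemma}

\subsection{Cross powers}

For $g,H\in L^2$ and $u\in V$ we have, in the sense of distributions,
\begin{equation}\label{product}
(g+\rt H)\cdot u=g\cdot u+H\cdot\rt u-\dv(u\times H).
\end{equation}
This suggests measuring a power density $P\in C_c^\infty(\Omega)$ by
\[
\|P\|_*=\inf\big\{\|E\|_{L^1}+\|F\|_{L^1}\ :\ P=E+\dv F,\ \ E\in C_c^\infty(\Omega),\ F\in C_c^\infty(\Omega;\R^3)\big\}.
\]
For a matrix $P=(P_{ab})$ we put $\|P\|_*=\sum_{a,b}\|P_{ab}\|_*$. We write $P(u,j)$ for the matrix $(j_a\cdot u_b)$.

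A family $(u,j)$ is called \emph{smooth} if $u_a\in V\cap C^\infty(\R^3)$ and $j_a\in C_c^\infty(\Omega)$ for all $a$. It is called \emph{separated} if $u_a\in V$, $j_a\in L^\infty$, and there is an open set $\Sigma\Subset\Omega$ such that all the $u_a$ vanish almost everywhere in $\Sigma$ and all the $j_a$ vanish outside $\Sigma$.

\subsection{Miscellaneous results}

We use the quadratic theorem of compensated compactness \cite{Tartar} in the following form. The passage from constant to continuous coefficients is done with a partition of unity.

\begin{lemma}\label{l.tartar}
Let $w^n_a\rightharpoonup0$ in $V$, and let $O\subset\R^3$ be open. Let $q(x;w,B)$ be a quadratic form in $(w,B)\in(\R^3)^N\times(\R^3)^N$, with coefficients continuous in $x\in O$. Assume that $q(x;w,B)\ge0$ whenever there is a unit vector to which all the $w_a$ are parallel and all the $B_a$ are orthogonal. Then
\[
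\liminf_{n\to\infty}\int\zeta\,q(x;w^n,\rt w^n)\ge0\qquad\text{for all }\zeta\in C_c(O),\ \zeta\ge0 .
\]
\end{lemma}

We also use three elementary facts.
\begin{itemize}
\item[(F1)] On a connected open subset of $\R^2$ or $\R^3$, a test function with zero integral is the divergence of a smooth field with compact support in that set.
\item[(F2)] Points have zero capacity in the plane. In any disc centered at $0$ there are test functions $\chi$, equal to $1$ near $0$, with $\|\nabla\chi\|_{L^2}$ arbitrarily small.
\item[(F3)] There is a smooth compactly supported vector field whose flow satisfies $\Phi_t(\ov\Omega)\subset\Omega$ for small $t>0$. It is obtained by gluing the inward directions of the Lipschitz charts.
\end{itemize}

\section{Oscillations of the electromagnetic field}\label{s.osc}

\subsection{Necessity of the inequalities}

\begin{proposition}\label{p.nec}
In Theorem \ref{t.main}, {\upshape(a)} implies {\upshape(c)}, and {\upshape(c)} implies {\upshape(d)}.
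\end{proposition}

\begin{proof}
Let $R_{\eps_n}\to R$ and fix an experiment. The fields of $\eps_n$ are $u^n_a=u_a+w^n_a$ with $w^n_a\rightharpoonup0$ in $V$. Its currents are
\[
j^n_a=s_a^2(\eps_n-1)u^n_a=j_a-L_{s_a}w^n_a .
\]
They converge weakly to $j_a$, so $j_a$ is supported in $\ov\Omega$. Outside $\ov\Omega$ we have $L_{s_a}w_a^n=0$, hence $\dv w_a^n=0$ and $\Delta w_a^n=s_a^2w_a^n$. Thus $w^n_a\to0$ in $C^1_{\rm loc}(\R^3\setminus\ov\Omega)$.

Let $M$ be admissible. The choice $\psi=0$ in \eqref{qM} shows that $\sum M_{ab}s_a^2\,u^n_a\cdot u^n_b\ge0$ in $\Omega$. Since the terms linear in $w^n$ tend to zero, we get
\[
0\le\sum_{a,b}\langle j^n_a,M_{ab}u^n_b\rangle=\sum_{a,b}\langle j_a,M_{ab}u_b\rangle-\sum_{a,b}\langle L_{s_a}w^n_a,M_{ab}w^n_b\rangle+o(1).
\]
By \eqref{product}, the last sum equals $\int q(x;w^n,\rt w^n)$, where
\[
q(x;w,B)=\sum_{a,b}\Big[M_{ab}\big(B_a\cdot B_b+s_a^2w_a\cdot w_b\big)+(w_b\times B_a)\cdot\nabla M_{ab}\Big].
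\]
Suppose that $w_a=\phi_ae$ and $B_a\perp e$ for a unit vector $e$. Then $q(x;w,B)=q_M(x,(\phi,\psi))$ with $\psi_a=e\times B_a$, and these vectors satisfy \eqref{coplanar}. So, for each $\delta>0$, Lemma \ref{l.tartar} applies to $q+\delta(|w|^2+|B|^2)$ in some neighborhood $O$ of $\ov\Omega$. We take $0\le\zeta\le1$ with $\zeta=1$ near $\ov\Omega$. The integral of $(1-\zeta)q$ tends to zero by the local convergence outside $\ov\Omega$. Letting $\delta\to0$, we obtain $\liminf\int q\ge0$, and \eqref{ineq} follows.

Assume now (c). We use a cone separation argument of the kind familiar from Agler's work on holomorphic functions \cite{Agler}. The functions $q_M$ form a subspace of $C(\ov\Omega\times Z)$. It contains a strictly positive function, obtained for $M=\Id$ near $\ov\Omega$. If $q_M=0$, then $\pm M$ are admissible and the sum in \eqref{ineq} vanishes. This sum is therefore a well-defined positive linear functional of $q_M$. By the M.~Riesz extension theorem it is given by a finite positive measure $\pi$ on $\ov\Omega\times Z$. Taking $M$ with a single non-zero entry gives \eqref{balance}.
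\end{proof}

\subsection{Reduction to finitely many plane waves}

For $\theta\in C_c^\infty(\Omega)$ and $z=(\phi,\psi)\in Z$, we define the matrix of functions
\[
Q_{ab}[\theta,z]=\theta^2\big(\psi_a\cdot\psi_b+s_a^2\phi_a\phi_b\big)-\dv\big(\theta^2\phi_b\psi_a\big).
\]

\begin{lemma}\label{l.reg}
Let $(u,j)\in(V\times V')^N$ satisfy \eqref{balance}, with the $j_a$ supported in $\ov\Omega$. For every $\delta>0$ there are a smooth family $(\hat u,\hat\jmath)$ and finitely many $\theta_i\in C_c^\infty(\Omega)$, $z_i\in Z$ such that
\[
\|(\hat u-u,\hat\jmath-j)\|^2<\delta,\qquad\Big\|P(\hat u,\hat\jmath)-\sum_iQ[\theta_i,z_i]\Big\|_*<\delta .
\]
\end{lemma}

\begin{proof}
We first move the currents inside $\Omega$. Let $\Phi_t$ be as in (F3), and let $T_tv=D\Phi_t^T\,(v\circ\Phi_t)$ be the pull-back of $v$ as a $1$-form. Pull-back commutes with the exterior derivative, so $(T_t)$ is a strongly continuous group on $V$. Its adjoint is then strongly continuous on $V'$. The family $u^t_a=T_{-t}u_a$, $j^t_a=T_t^*j_a$ converges to $(u,j)$ as $t\to0$, and $j^t_a$ is supported in $\Phi_t(\ov\Omega)$. Moreover
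\[
\langle j^t_a,\xi u^t_b\rangle=\langle j_a,(\xi\circ\Phi_t)\,u_b\rangle .
\]
Let $\pi^t$ be the image of $\pi$ under $(x,z)\mapsto(\Phi_t(x),z)$. As $D\Phi_t=\Id+O(t)$, the distribution $j_a^t\cdot u_b^t$ is given by \eqref{balance} with $\pi^t$ in place of $\pi$, up to a term $\dv F_{ab}^t$. Here $F^t_{ab}$ is a vector measure of total variation $O(t)$, supported in $\Phi_t(\ov\Omega)$.

Fix a small $t>0$. Let $\vartheta_r\in C_c^\infty(B_r)$ be such that $\varrho_r=\vartheta_r^2$ has integral $1$, and put $\hat u=\varrho_r*u^t$, $\hat\jmath=\varrho_r*j^t$. For small $r$ this family is smooth and close to $(u^t,j^t)$. Write $j_a^t=g_a+\rt H_a$ with $g_a,H_a\in L^2$ compactly supported in $\Omega$. For $v,w\in L^2$, the difference $(\varrho_r*v)(\varrho_r*w)-\varrho_r*(vw)$ tends to $0$ in $L^1$. So \eqref{product} gives
\[
\big\|P(\hat u,\hat\jmath)-\varrho_r*P(u^t,j^t)\big\|_*\to0\qquad(r\to0).
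\]
Finally,
\[
\varrho_r*P(u^t,j^t)=\int Q[\vartheta_r(\cdot-x),z]\,d\pi^t(x,z)+\dv(\varrho_r*F^t).
\]
The last term has norm $O(t)$, uniformly in $r$. For fixed $r$, the integral is a uniform limit of Riemann sums. Their coefficients are non-negative and can be absorbed in the functions $\theta_i$.
\end{proof}

\subsection{Absorbing one plane wave}

The next lemma removes one term $Q[\theta,z]$ from the cross powers without changing the sources $L_{s_a}u_a+j_a$.

\begin{lemma}\label{l.osc}
Let $(u,j)$ be smooth, $\theta\in C_c^\infty(\Omega)$, $z\in Z$ and $\delta>0$. Every weak neighborhood of $0$ in $V^N$ contains a family $w_a\in C_c^\infty(\Omega;\R^3)$ such that $\tilde u_a=u_a+w_a$ and $\tilde\jmath_a=j_a-L_{s_a}w_a$ satisfy
\[
\big\|P(\tilde u,\tilde\jmath)-P(u,j)+Q[\theta,z]\big\|_*<\delta .
\]
\end{lemma}

\begin{proof}
Let $n$ be a unit vector orthogonal to all the $\psi_a$. Given $\gamma>0$, choose a smooth $1$-periodic function $g$ with
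\[
\int_0^1g=0,\qquad\int_0^1g^2=1,\qquad\int_0^1|g|\le\gamma .
\]
Let $G$ and $\Gamma$ be periodic primitives of $g$ and $g^2-1$. A subscript $\lambda$ will mean evaluation at $\lambda\,n\cdot x$. We put
\[
w_a=\lambda^{-1}\big[\phi_a\nabla(\theta G_\lambda)-\theta G_\lambda\psi_a\big].
\]
As $\lambda\to\infty$ we have, uniformly,
\[
w_a=\theta g_\lambda\phi_a\,n+O(\lambda^{-1}),\qquad\rt w_a=\theta g_\lambda\,\psi_a\times n+O(\lambda^{-1}).
\]
In particular $w_a\rightharpoonup0$ in $V$. Now
\[
\tilde\jmath_a\cdot\tilde u_b-j_a\cdot u_b=j_a\cdot w_b-(L_{s_a}w_a)\cdot u_b-(L_{s_a}w_a)\cdot w_b .
\]
By \eqref{product}, the first two terms have norm at most $C(\|w\|_{L^1}+\|\rt w\|_{L^1})$, with $C$ depending only on $(u,j)$ and the $s_a$. This is at most $C'\gamma+o(1)$, where $C'$ does not depend on $g$.

For the third term we use \eqref{product} again, together with $(\psi_a\times n)\cdot(\psi_b\times n)=\psi_a\cdot\psi_b$ and $n\times(\psi_a\times n)=\psi_a$. Up to an error $O(\lambda^{-1})$ in the norm $\|\cdot\|_*$, we find that $(L_{s_a}w_a)\cdot w_b$ equals
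\[
g_\lambda^2\theta^2\big(\psi_a\cdot\psi_b+s_a^2\phi_a\phi_b\big)-\dv\big(g_\lambda^2\theta^2\phi_b\psi_a\big)=g_\lambda^2\,Q_{ab}[\theta,z].
\]
The equality holds because $\psi_a\cdot\nabla g_\lambda=0$; this is where \eqref{coplanar} is needed. Finally
\[
(g_\lambda^2-1)Q_{ab}=\lambda^{-1}\big[\dv(\Gamma_\lambda Q_{ab}\,n)-\Gamma_\lambda\,n\cdot\nabla Q_{ab}\big]
\]
has norm $O(\lambda^{-1})$. We choose first $\gamma$ small, then $\lambda$ large.
\end{proof}

\section{Separation of fields and currents}\label{s.circuit}

The fields and currents of a perfect conductor have disjoint supports, so their cross powers vanish. This section proves a stable converse, in which the frequencies play no role.

\begin{proposition}\label{p.sep}
There is a constant $C_N$, depending only on $N$, with the following property. For every smooth family $(u,j)$ and every $\delta>0$ there is a separated family $(u',j')$ such that
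\[
\|(u'-u,j'-j)\|^2\le C_N\|P(u,j)\|_*+\delta .
\]
\end{proposition}

It is essential that $C_N$ does not depend on $(u,j)$, because the proposition will be applied to the strongly oscillating families of Lemma \ref{l.osc}.

\subsection{Circuits and their nodes}

We work with conductors that taper to points. Let $\mathcal M$ be the space of measures on $\R^N$ of the form
\[
\nu=\sum_kI_k\,\delta_{U_k},\qquad I_k,U_k\in\R^N,\qquad\sum_kI_k=0,
\]
the sum being finite. One should think of $I_k$ and $U_k$ as the lists of the $N$ intensities and the $N$ potentials of a conductor. The \emph{power} of $\nu$ is the matrix $\mathcal P(\nu)=\sum_kI_k\otimes U_k$. We denote by $\tau_U\nu$ the translate of $\nu$ by $U\in\R^N$. It has the same power as $\nu$.

\begin{definition}\label{d.circuit}
A \emph{circuit} is a family $(u,j)\in(V\times V')^N$, with the $j_a$ in $L^{4/3}$ and compactly supported in $\Omega$, together with a finite set $X\subset\Omega$ of \emph{nodes}, such that the following holds.
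\begin{itemize}
\item[(i)] The $j_a$ are locally bounded outside $X$. All the $u_b$ vanish almost everywhere in an open set containing $\bigcup_a\supp j_a\setminus X$.
\item[(ii)] For each node $x$ there are finitely many open convex cones $C_k$ with apex $x$, whose closures meet only at $x$, and vectors $I_k,U_k\in\R^N$ with $\sum I_k=0$, such that in a ball centered at $x$
\[
j_a=\sum_kI_{k,a}J_k,\qquad u_b=\nabla v_b,\qquad v=U_k\ \text{ on }C_k .
\]
Here $v=(v_b)\in H^1\cap L^\infty$. The field $J_k$ is radial and homogeneous of degree $-2$ about $x$, smooth away from $x$, supported in $C_k\cup\{x\}$, and has outward flux $1$.
\end{itemize}
The measure $\nu_x=\sum I_k\delta_{U_k}$ is defined up to a translation, since $v$ is defined up to a constant. The node is \emph{balanced} if $\nu_x=0$.
\end{definition}

At a balanced node, the conductors with the same list of potentials can be soldered together without violating Kirchhoff's law.

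\begin{lemma}\label{l.solder}
A circuit whose nodes are all balanced is a limit in $(V\times V')^N$ of separated families.
\end{lemma}

\begin{proof}
We modify the circuit near one node, which we take to be $0$. For each value $U$ taken by the $U_k$, choose a connected open set $O_U\subset B_2$ such that
\[
O_U\setminus\ov{B_1}=\bigcup_{k:\,U_k=U}C_k\cap\big(B_2\setminus\ov{B_1}\big),
\]
in such a way that the sets $O_U$ have disjoint closures. This is possible in dimension three: we join the truncated cones of each group by arcs running in $B_1$, all the arcs being disjoint, and thicken the arcs.

Let $\zeta$ be smooth and radial, with $0\le\zeta\le1$, $\zeta=0$ in $B_{5/4}$ and $\zeta=1$ outside $B_{7/4}$. The function $\dv\big(\zeta\sum_{k:\,U_k=U}I_{k,a}J_k\big)$ belongs to $C_c^\infty(O_U)$. Its integral is $\sum_{k:\,U_k=U}I_{k,a}$, which is zero because the node is balanced. By (F1) it equals $\dv Y_{U,a}$ for some $Y_{U,a}\in C_c^\infty(O_U;\R^3)$. Choose also $v^*\in C_c^\infty(\R^3;\R^N)$ equal to $U$ on each $O_U$. For small $r$ we replace $j_a$ and $u_b$ in $B_{2r}$ by $j^r_a$ and $\nabla v^r_b$, where
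\[
j^r_a=\zeta\Big(\frac xr\Big)j_a-\frac1{r^2}\sum_UY_{U,a}\Big(\frac xr\Big),\qquad
v^r=\zeta\Big(\frac xr\Big)v+\Big(1-\zeta\Big(\frac xr\Big)\Big)v^*\Big(\frac xr\Big).
\]
Nothing changes outside $B_{7r/4}$, since the supports of the $Y_{U,a}$ can be taken in $\ov{B_{7/4}}$ or, in any case, in a compact subset of $B_2$, beyond which the circuit is untouched. In $B_{2r}$ the new currents are bounded and supported in $\bigcup_UrO_U$, and $v^r=U$ on $rO_U$. So the new fields vanish near the support of the new currents in this ball.

The difference $j^r_a-j_a$ has the form $r^{-2}K_a(x/r)$, where $K_a\in L^{4/3}$ is a fixed, compactly supported, divergence-free field. Its $L^{4/3}$ norm is $O(r^{1/4})$, so it tends to $0$ in $V'$ by Lemma \ref{l.L43}. The change in the fields is a gradient, and
\[
\int|\nabla(v^r-v)|^2\le C\int_{B_{2r}}|\nabla v|^2+Cr\to0,
\]
because $v$ is bounded. Doing this at every node gives separated families.
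\end{proof}

\subsection{Spindles}

Let $\ell>0$ and $0<\tau\le1$, and let $(x_1,x_2,t)$ be direct orthonormal coordinates. Put
\[
d(t)=\min(t,\ell-t),\qquad y=\frac{(x_1,x_2)}{\tau d(t)} .
\]
The \emph{spindle} of length $\ell$ and aperture $\tau$ is the double cone $S=\{0<t<\ell,\ y\in D\}$. Its \emph{initial} and \emph{final tips} are the points of the axis with $t=0$ and $t=\ell$. Functions of $y$ are extended by zero outside $S$. In these coordinates
\[
dx=(\tau d)^2\,dy\,dt,\qquad\nabla y_i=\frac{e_i-\tau d'y_i\,e_3}{\tau d}.
\]
Hence, \emph{whatever the aperture},
\begin{equation}\label{spindle}
\int_S|\eta_1(y)\nabla y_1+\eta_2(y)\nabla y_2|^2\le2\ell\int_D\big(\eta_1^2+\eta_2^2\big).
\end{equation}
In particular $v(y)\in H^1(\R^3)$ for $v\in C_c^\infty(D)$. For $\rho\in C_c^\infty(D)$ we define the current
\[
J[\rho]=\rho(y)\,\nabla y_1\times\nabla y_2=\frac{\rho(y)}{(\tau d)^2}\,\big(\tau d'y_1,\ \tau d'y_2,\ 1\big).
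\]
It belongs to $L^{4/3}$, and near each tip it is radial and homogeneous of degree $-2$. It carries the intensity $\int_D\rho$ from the initial tip $x^0$ to the final tip $x^1$:
\begin{equation}\label{Jrho}
\dv J[\rho]=(\delta_{x^0}-\delta_{x^1})\int_D\rho,\qquad\int J[\rho]\,dx=(x^1-x^0)\int_D\rho .
\end{equation}
If $\rho=\partial_1\eta_2-\partial_2\eta_1$ with $\eta_i\in C_c^\infty(D)$, then
\begin{equation}\label{Jcurl}
J[\rho]=\rt\big(\eta_1(y)\nabla y_1+\eta_2(y)\nabla y_2\big)\quad\text{in }\R^3 .
\end{equation}
Away from the tips this is the chain rule for Lipschitz maps. The tips do not contribute, since the field in parentheses grows only like the inverse of the distance to them.

\begin{definition}
A \emph{pattern} consists of the following data:
\begin{itemize}
\item finitely many open discs $D_k\Subset D$ with disjoint closures, and vectors $I_k\in\R^N$ with $\sum I_k=0$;
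\item functions $\eta_1,\eta_2\in C_c^\infty(D;\R^N)$ such that $\rho:=\partial_1\eta_2-\partial_2\eta_1=\sum_kI_k\rho^k$, where $\rho^k\in C_c^\infty(D_k)$ has integral $1$;
\item functions $v^0,v^1\in C_c^\infty(D;\R^N)$, equal to constants $U^0_k,U^1_k$ on $D_k$.
\end{itemize}
Its \emph{end measures} are $\nu^i=\sum_kI_k\delta_{U^i_k}$, $i=0,1$. Its \emph{cost} at length $\ell$ is
\[
\ell\big(\|\eta\|^2+\|\nabla v^0\|^2+\|\nabla v^1\|^2\big)+\ell^{-1}\|\nabla(v^1-v^0)\|^2,
\]
where the norms are those of $L^2(D)$.
\end{definition}

Let $\beta(t)$ be smooth and monotone, equal to $0$ for $t\le\ell/3$ and to $1$ for $t\ge2\ell/3$, with $|\beta'|\le4/\ell$. To \emph{install} a pattern in a spindle $S\Subset\Omega$ is to form
\begin{equation}\label{install}
j_a=J[\rho_a],\qquad u_b=(1-\beta)\,\nabla\big[v^0_b(y)\big]+\beta\,\nabla\big[v^1_b(y)\big].
\end{equation}
This is a circuit. Its nodes are the two tips, with measure $\nu^0$ at the initial tip and $-\nu^1$ at the final one. We have $\rt u_b=\nabla\beta\times\nabla[(v^1_b-v^0_b)(y)]$. By \eqref{spindle} and \eqref{Jcurl}, if patterns are installed in \emph{disjoint} spindles, then the sum $(u,j)$ of the resulting families satisfies
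\begin{equation}\label{cost}
\|(u,j)\|^2\le C\times(\text{sum of the costs}),
\end{equation}
with an absolute constant $C$.

Three remarks on patterns will be used.
\begin{itemize}
\item By (F1), every $\nu\in\mathcal M$ is the common end measure of a pattern with $v^0=v^1$.
\item A pattern can be shrunk into any disc $y_0+rD\subset D$, by replacing $v^i$ with $v^i(\frac{y-y_0}r)$ and $\eta$ with $\frac1r\eta(\frac{y-y_0}r)$. This changes neither the end measures nor the cost.
\item Patterns shrunk into disjoint discs can be added. Their end measures and their costs then add.
\end{itemize}
We also fix once and for all a scalar \emph{two-wire pattern} $(\eta^*,v^*)$. It has two discs, with intensities $1,-1$ and potentials $1,0$.

\subsection{Ideal transformers}

A \emph{stub} is a pattern with $\nu^1=0$, together with a length. Once it is installed, its final tip is balanced. The next lemma says that any node can be balanced by short stubs, at a price which depends only on its power.

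\begin{lemma}\label{l.transf}
Let $\ell_0>0$. For $\nu\in\mathcal M$, let $c(\nu)$ be the infimum of the total cost of the finite families of stubs, of lengths at most $\ell_0$, whose measures $\nu^0$ add up to $\nu$. Then
\[
c(\nu)\le C\sum_{a,b}|\mathcal P(\nu)_{ab}|,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The function $c$ is subadditive and even. So the relation $\nu\sim\nu'$ defined by $c(\nu-\nu')=0$ is an equivalence relation. It is compatible with sums and differences, and it preserves $c$.

\para{Step 1: $\nu\sim\tau_U\nu$.}
Fix two patterns with $v^0=v^1$, whose end measures are $\nu$ and $-\tau_U\nu$ respectively. Given $\ell\le\min(\ell_0,1)$, use (F2) to choose $\chi\in C_c^\infty(\frac12D)$, equal to $1$ near $0$, with $\|\nabla\chi\|\le\ell$. Shrink the first pattern into a disc on which $\chi=1$, shrink the second into a disc disjoint from $\frac12D$, and add them. Then replace $v^1$ by $v^0+\chi U$. The resulting pattern has
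\[
\nu^0=\nu-\tau_U\nu,\qquad\nu^1=\tau_U\nu-\tau_U\nu=0 .
\]
As shrinking does not change the norms, its cost at length $\ell$ is $O(\ell)$. We let $\ell\to0$.

\para{Step 2: dipoles.}
For $I,U\in\R^N$ put $[I,U]=I(\delta_U-\delta_0)$. This expression is linear in $I$. It is additive in $U$ modulo $\sim$, by Step 1 and the identity
\[
[I,U+U']-[I,U]-[I,U']=\tau_U[I,U']-[I,U'] .
\]
Consequently $[I,qU]\sim[qI,U]$ for every rational $q$.

The pattern $\eta=I\eta^*$, $v^0=Uv^*$, $v^1=0$ has $\nu^0=[I,U]$ and $\nu^1=0$. Its cost is at most $C(\ell|I|^2+\ell|U|^2+|U|^2/\ell)$. For $I,U\ne0$ and a large integer $m$, we apply this to $[mI,U/m]\sim[I,U]$ with $\ell=|U|/(m^2|I|)$. Letting $m\to\infty$, we obtain
\begin{equation}\label{dipole}
c([I,U])\le2C\,|I|\,|U| .
\end{equation}

\para{Step 3: conclusion.}
For $\lambda$ real and $q$ rational,
\[
[I,\lambda U]-[\lambda I,U]\sim[I,(\lambda-q)U]-[(\lambda-q)I,U].
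\]
Letting $q\to\lambda$ and using \eqref{dipole}, we find $[I,\lambda U]\sim[\lambda I,U]$. Since $\sum I_k=0$, it follows that
\[
\nu=\sum_k[I_k,U_k]\sim\sum_b\Big[\sum_kU_{k,b}I_k,\ \iota_b\Big].
\]
The vectors $\sum_kU_{k,b}I_k$ are the columns of $\mathcal P(\nu)$, and \eqref{dipole} ends the proof.
\end{proof}

\subsection{Construction of the network}

\begin{proof}[Proof of Proposition \ref{p.sep}]
Write $j_a\cdot u_b=E_{ab}+\dv F_{ab}$ with $E_{ab},F_{ab}$ smooth and compactly supported in $\Omega$. By Lemma \ref{l.solder}, it is enough to find a circuit with balanced nodes whose squared distance to $(u,j)$ is at most
\[
C_N\sum_{a,b}\big(\|E_{ab}\|_{L^1}+\|F_{ab}\|_{L^1}\big)
\]
plus an arbitrarily small error. Let $K$ be the union of the supports of all the $j_a$, $E_{ab}$, $F_{ab}$, and fix $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $K$.

\para{Step 1: a lattice of antennas.}
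Let $\gamma>0$. By (F2), choose $\chi\in C_c^\infty(D)$ with $\|\nabla\chi\|\le\gamma$ and $\chi=1$ on a disc $D_0$. Choose three discs $D',D'',D'''\Subset D_0$ with disjoint closures, and $\rho_0\in C_c^\infty(D')$ with integral $1$.

We orient the edges of the lattice $h\Z^3$ along $e_1,e_2,e_3$. Each edge $e$, with midpoint $m_e$, is the axis of a spindle $S_e$ of length $h$ and aperture $1/2$. Its transverse coordinate is denoted by $y^e$, and parallel edges use the same frame. The closures of these spindles meet only at lattice points. We set
\[
p^h(x)=\sum_e\chi(y^e)\,(x-m_e),\qquad b_k^h=h^2\sum_{e\parallel e_k}J_e[\rho_0].
\]
Then $p^h(x)=h\,p^1(x/h)$ and $b^h_k(x)=b^1_k(x/h)$, where $p^1$ and $b^1_k$ are $\Z^3$-periodic. By \eqref{spindle} and Poincar\'e's inequality, the mean of $|\nabla p^1|^2$ is at most $C\gamma^2$. By \eqref{Jrho}, the field $b^1_k\in L^{4/3}_{\rm loc}$ is divergence-free and has mean $e_k$.

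We freeze slowly varying coefficients near the lattice points. Fix $\kappa\in C_c^\infty(B_1)$ equal to $1$ near $0$, and for $g\in C_c^\infty(\Omega)$ put
\[
g^\flat(x')=g(x')-\sum_{x\in h\Z^3}\kappa\Big(\frac{x'-x}{h^2}\Big)\big(g(x')-g(x)\big).
\]
For small $h$, the function $g^\flat$ belongs to $C_c^\infty(\Omega)$ and is bounded in $C^1$ uniformly in $h$. It equals $g(x)$ near each lattice point $x$. It differs from $g$ only in the balls of radius $h^2$ around these points.

With $g_{bk}=\zeta\,u_b\cdot e_k$, we define
\[
u^h_b=(1-\zeta)u_b+\sum_kg_{bk}^\flat\,\nabla(x_k-p^h_k),\qquad j^h_a=\sum_k(j_a\cdot e_k)^\flat\,b^h_k .
\]
We have $g_{bk}^\flat\to g_{bk}$ in $H^1$ and $\rt(g^\flat_{bk}\nabla p^h_k)=\nabla g^\flat_{bk}\times\nabla p^h_k$. Hence
\[
\limsup_{h\to0}\|u^h_b-u_b\|_V\le C(u,\zeta)\,\gamma .
\]
Next, $\dv j^h_a=\sum_k\nabla(j_a\cdot e_k)^\flat\cdot b^h_k$. As $h\to0$, $b^h_k\rightharpoonup e_k$ in $L^{4/3}(\Omega)$, and the $L^{4/3}$ norm of $b_k^h$ on the small balls meeting $\Omega$ tends to $0$. So $j^h_a\rightharpoonup j_a$ and $\dv j^h_a\rightharpoonup\dv j_a$ in $L^{4/3}$, and $j^h_a\to j_a$ in $V'$ by Lemma \ref{l.L43}. Thus $(u^h,j^h)$ is as close to $(u,j)$ as we wish, if we choose first $\gamma$ and then $h$ small.

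\para{Step 2: the power at the nodes.}
Let $X$ be the set of lattice points at distance at most $2h$ from $K$. It has $O(h^{-3})$ elements. For small $h$, every spindle on which $j^h$ does not vanish has both tips in $X$, and every spindle with a tip in $X$ lies in the interior of $\{\zeta=1\}$.

In such a spindle, $x-p^h(x)=m_e$ on $\{y^e\in D_0\}$. So all the $u^h_b$ vanish on this set, while the currents are confined to $\{y^e\in D'\}$. Near $x\in X$ we have $u^h_b=\nabla v_b$ with
\[
v_b(x')=u_b(x)\cdot\big(x'-x-p^h(x')\big).
\]
Therefore $(u^h,j^h)$ is a circuit with nodes $X$. Six conductors issue from $x$. The one in direction $\pm e_k$ has intensities $\pm h^2j_a(x)\cdot e_k$ and potentials $\pm\frac h2u_b(x)\cdot e_k$. Hence
\begin{equation}\label{nodepower}
\mathcal P(\nu_x)_{ab}=h^3\,j_a(x)\cdot u_b(x).
\end{equation}

\para{Step 3: cables.}
For an edge $e$ parallel to $e_k$, put $\Phi_{ab}(e)=-h^2F_{ab}(m_e)\cdot e_k$. For each pair $(a,b)$ with $\Phi_{ab}(e)\ne0$, consider the pattern
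\[
\eta=\operatorname{sign}(\Phi_{ab})\,|\Phi_{ab}|^{1/2}\,\iota_a\,\eta^*,\qquad v^0=v^1=|\Phi_{ab}|^{1/2}\,\iota_b\,v^* .
\]
We shrink these patterns into disjoint discs of $D''$, add them, and install the sum in $S_e$. Its cost is at most $Ch\sum_{a,b}|\Phi_{ab}(e)|$, where $C$ does not depend on the size of $D''$. The total cost of the cables is thus at most $C\sum\|F_{ab}\|_{L^1}+o(1)$ as $h\to0$.

The cables lie in a region where $u^h$ and $j^h$ vanish. Adding them to $(u^h,j^h)$ therefore gives again a circuit with nodes $X$. Near a tip, the potential of Step 2 is constant on $\{y^e\in D''\}$, so it only translates the end measure of the cable. The cable on $e$ thus adds $\Phi(e)$ to the power at its initial tip and $-\Phi(e)$ at its final tip. By \eqref{nodepower}, the new node measures satisfy
\begin{align*}
\mathcal P(\nu_x)_{ab}&=h^3(j_a\cdot u_b)(x)-h^2\sum_k\Big(F_{ab}\big(x+\tfrac h2e_k\big)-F_{ab}\big(x-\tfrac h2e_k\big)\Big)\cdot e_k\\
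&=h^3E_{ab}(x)+O(h^4).
\end{align*}
It follows that $\sum_{x\in X}|\mathcal P(\nu_x)_{ab}|\to\|E_{ab}\|_{L^1}$. We now fix $h$ small.

\para{Step 4: stubs.}
For $x\in X$, let $e$ be the edge from $x$ to $x+he_1$. The set $\{y^e\in D''',\ t<h/2\}$ is a truncated open cone with apex $x$, on which all the fields and currents built so far vanish. We normalize the potential $v$ near $x$ to be zero on this cone, which fixes $\nu_x$.

By Lemma \ref{l.transf} there are finitely many stubs, of lengths at most $h/4$, whose measures $\nu^0$ add up to $-\nu_x$. Their total cost exceeds $C\sum|\mathcal P(\nu_x)_{ab}|$ by as little as we wish. We install them in spindles with initial tip $x$, whose closures meet only at $x$ and are otherwise contained in the truncated cone. This is possible with distinct axes and small apertures, and \eqref{cost} does not depend on the apertures.

After all the stubs are added, the nodes of $X$ are balanced, and so are the final tips of the stubs. By \eqref{cost}, applied once to the cables and once to the stubs, this circuit is at the required distance from $(u,j)$.
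\end{proof}

\section{Proof of the main result}\label{s.proof}

Clearly (b) implies (a), and Proposition \ref{p.nec} gives (a)$\Rightarrow$(c)$\Rightarrow$(d). It remains to prove that (d) implies (b). There are two steps:
\begin{itemize}
\item a separated family is realized by a two-phase dielectric of large contrast;
\item by Sections \ref{s.osc} and \ref{s.circuit}, any experiment satisfying \eqref{balance} can be replaced by a separated family with strongly close sources and weakly close fields.
\end{itemize}

\subsection{From separated families to dielectrics}

\begin{lemma}\label{l.contrast}
Let $(u',j')$ be separated, with associated open set $\Sigma$. Put $f'_a=L_{s_a}u'_a+j'_a$ and $\eps_m=1+m1_\Sigma$. Then $R_{\eps_m}(s_a)f'_a\to u'_a$ strongly in $V$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Since $u'_a=0$ in $\Sigma$, the difference $w=R_{\eps_m}(s_a)f'_a-u'_a$ solves $L_{s_a}w+s_a^2m1_\Sigma w=j'_a$. As $j_a'$ is bounded and vanishes outside $\Sigma$, testing with $w$ gives
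\[
\langle L_{s_a}w,w\rangle=\int_\Sigma\big(j'_a\cdot w-s_a^2m|w|^2\big)\le\frac{\|j'_a\|_{L^2}^2}{4s_a^2m}.\qedhere
\]
\end{proof}

\subsection{End of the proof}

Let $R$ satisfy (d). By Lemma \ref{l.compact}, it suffices to show that $R$ belongs to the closure of the two-phase responses for pointwise weak convergence. So we fix an experiment $(s_a,f_a)_{a\le N}$, with fields and currents $(u,j)$, a finite subset $\mathcal G$ of the unit ball of $V'$, and $\delta>0$. We look for a two-phase dielectric $\eps$ such that
\begin{equation}\label{goal}
|\langle g,R_\eps(s_a)f_a-u_a\rangle|\le C\delta\qquad\text{for all }g\in\mathcal G\text{ and all }a .
\end{equation}
Here and below, $C$ depends only on $N$ and the $s_a$.

Lemma \ref{l.reg} gives a smooth family $(\hat u,\hat\jmath)$ and finitely many $(\theta_i,z_i)$ with
\[
\|(\hat u-u,\hat\jmath-j)\|<\delta,\qquad\Big\|P(\hat u,\hat\jmath)-\sum_iQ[\theta_i,z_i]\Big\|_*<\delta^2 .
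\]
We apply Lemma \ref{l.osc} once for each $i$, each time to the family produced by the previous application. We obtain a smooth family $(\tilde u,\tilde\jmath)$ such that
\[
L_{s_a}\tilde u_a+\tilde\jmath_a=L_{s_a}\hat u_a+\hat\jmath_a,\qquad\|P(\tilde u,\tilde\jmath)\|_*<2\delta^2,\qquad|\langle g,\tilde u_a-\hat u_a\rangle|<\delta\quad(g\in\mathcal G).
\]
Proposition \ref{p.sep} then gives a separated family $(u',j')$ with $\|(u'-\tilde u,j'-\tilde\jmath)\|\le C\delta$. Its sources $f'_a=L_{s_a}u'_a+j'_a$ and its fields satisfy
\[
\|f'_a-f_a\|_{V'}\le C\delta,\qquad|\langle g,u'_a-u_a\rangle|\le C\delta\quad(g\in\mathcal G).
\]
By Lemma \ref{l.contrast} there is a two-phase dielectric $\eps$ with $\|R_\eps(s_a)f'_a-u'_a\|_V\le\delta$ for all $a$. The bound in Lemma \ref{l.compact} does not depend on $\eps$, so $\|R_\eps(s_a)(f_a-f'_a)\|_V\le C\delta$. This proves \eqref{goal}, and Theorem \ref{t.main} follows.\qed

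\begin{remark}\label{r.pec}
The response $R_\Sigma$ of a perfect conductor occupying an open set $\Sigma\Subset\Omega$ is defined by solving $L_su=f$ variationally in $\{u\in V:\ u=0\text{ a.e. in }\Sigma\}$. It is the limit of $R_{1+m1_\Sigma}$ as $m\to\infty$, hence attainable. In the proof above, $u'_a=R_\Sigma(s_a)f'_a$ exactly, so \eqref{goal} also holds with $R_\Sigma$ in place of $R_\eps$. Conditions (c) and (d) therefore also characterize the limits of arbitrary sequences of perfectly conducting obstacles in $\Omega$.
\end{remark}

\end{document}
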